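\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\dR}{\dim_{\mathrm{Rok}}}
\newcommand{\cdim}{\operatorname{cdim}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathbb{M}}

\begin{document}

\title[Additive nuclear dimension estimates]{Additive nuclear dimension estimates\\ for compact quantum group actions}
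\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, if a second countable compact quantum group acts with Rokhlin dimension $d$ on a separable C*-algebra of nuclear dimension $n$, then the fixed point algebra and the crossed product have nuclear dimension at most $n+d+2$. The previously known bound is $(n+1)(d+1)-1$. For compact matrix quantum groups, and in particular for finite groups and compact Lie groups, we obtain the bound $n+2$, whatever the finite value of $d$. For C*-algebras of type I the summand $2$ can be omitted, and the bound $n+d$ is attained. The main ingredient is a general result of independent interest: when the nuclear dimension of a separable C*-algebra is finite, it exceeds by at most two the largest dimension of a commutative quotient of a hereditary subalgebra. For C*-algebras of type I the two numbers are equal.
\end{abstract}

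\maketitle

\section{Introduction}

Rokhlin dimension measures how far an action on a C*-algebra is from having the Rokhlin property. It was defined for finite groups in \cite{HWZ}, for compact groups in \cite{Ga1}, and for compact quantum groups by Gardella, Kalantar, and Lupini in \cite{GKL}. Its principal use is to transfer finite nuclear dimension to fixed point algebras and crossed products. For an action $\alpha$ of a compact quantum group $G$ on a C*-algebra $A$, the estimate of \cite[Section 6]{GKL}, which extends those of \cite{HWZ,Ga2}, reads
\begin{equation}\label{eq:product}
\dn(A^\alpha)+1\leq(\dR(A,\alpha)+1)(\dn(A)+1).
\end{equation}
A product appears because every pair consisting of a Rokhlin tower and a color of $A$ receives a color of its own. We know of no better general estimate, even for finite groups. The bundle methods of \cite{GHS} for actions with commuting towers also lead to multiplicative bounds.

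In other contexts, much is now known about saving colors. It is proved in \cite{O1} that separable nuclear $\Z$-stable C*-algebras have nuclear dimension at most one, and that in the absence of elementary subquotients finite nuclear dimension implies $\Z$-stability. Uniform Roe algebras are treated in \cite{GLZZ}. When commutative subquotients of positive dimension are present, progress has come from the study of particular classes of extensions \cite{BW,GT,ENSW,EFS}. For arbitrary extensions the best available bound is still the sum of the numbers of colors; see \cite{EFS}.

The purpose of this paper is to replace the product in \eqref{eq:product} with a sum. For second countable $G$ and separable $A$ we prove in Theorem \ref{thm:main} that
\begin{equation}\label{eq:sum}
\dn(G\ltimes_\alpha A)=\dn(A^\alpha)\leq\dn(A)+\dR(A,\alpha)+2
\end{equation}
whenever the right-hand side is finite. If $G$ is a compact matrix quantum group, then the term $\dR(A,\alpha)$ can be deleted. If $A$ is of type I, then the summand $2$ can be deleted. Actions of Cantor groups on compact spaces show that \eqref{eq:sum} is optimal up to this summand.

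We reach \eqref{eq:sum} by comparing nuclear dimension with a commutative invariant. Let $\cdim(A)$ be the supremum of the covering dimensions of the spaces of characters of the hereditary subalgebras of $A$. These spaces are also singled out in \cite[Problem LXXXI]{STW}. We show that
\[
\cdim(A)\leq\dn(A)\leq\cdim(A)+2
\]
for every separable $A$ of finite nuclear dimension, and that $\dn(A)=\cdim(A)$ for every separable $A$ of type I. The inequality \eqref{eq:product} is then needed only to know that $\dn(A^\alpha)$ is finite, and the rest is a problem about free actions of classical compact groups on spaces. As a byproduct, the extension problem \cite[Problem LXXXII]{STW} is solved up to an additive constant in general, and exactly when the quotient is of type I.

The statement that one would most like to have is \eqref{eq:sum} without the summand $2$. We prove it for C*-algebras of type I, for C*-algebras without elementary subquotients, and for compact matrix quantum groups when $\dR(A,\alpha)\geq2$. We have not been able to decide it in general, and we do not improve the companion estimate of \cite{GKL} for decomposition rank. Our results beyond type I depend on the preprints \cite{O1,O2}, through the statements recalled in Theorem \ref{thm:O}.

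There are four further sections. Section \ref{sec:colors} sets up a calculus of colors in ultrapowers. In Section \ref{sec:merging} we show that a color of a certain kind can absorb any much finer color, and we deduce the results on type I algebras. Section \ref{sec:cdim} contains the comparison between $\dn$ and $\cdim$. Actions are studied in Section \ref{sec:rokhlin}, which ends with the main theorem and the examples.

We abbreviate ``completely positive and contractive'' to c.p.c., and all order zero maps are understood to be c.p.c. An order zero map $\varphi$ on a unital C*-algebra has the form $\varphi(1)\pi(\cdot)$, where the \emph{supporting homomorphism} $\pi$ takes values in the bidual and commutes with $\varphi(1)$, and we set $f(\varphi)=f(\varphi(1))\pi(\cdot)$ \cite{WZ1}. A c.p.c.\ map has order zero if and only if $\varphi(x)\varphi(x')=\varphi(1)\varphi(xx')$ for all $x,x'$. Order zero maps on a finite-dimensional C*-algebra lift along quotient maps, and approximately order zero maps on it are close to order zero maps \cite{Lo}. We use freely the permanence properties of nuclear dimension \cite[Section 2]{WZ2} and of decomposition rank \cite[Section 3]{KW}, as well as classical dimension theory \cite{En}. We write $\her(h)$ for the hereditary subalgebra generated by $h$, and $\M$ for $M_2\oplus M_3$. The notation $x\approx_\varepsilon x'$ means $\|x-x'\|\leq\varepsilon$.

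\section{Colors in ultrapowers}\label{sec:colors}

Throughout this section, $A$ is a separable unital C*-algebra.

\subsection{Monochrome elements}

Ultrafilters are nonprincipal and live on countable sets, and $\omega$ is a fixed ultrafilter on $\mathbb N$. An ultraproduct $\prod_\U A_{\V_i}$ of ultrapowers of $A$ is again an ultrapower of $A$, for the ultrafilter that computes iterated limits. It contains $A_\U$. An element represented by a family $x_i\in A_{\V_i}\cap A'$ commutes with all of $A_\U$.

\begin{definition}
An element $y\in A_\U$ is \emph{monochrome up to $(\G,\varepsilon)$}, for $\G\subseteq A$ and $\varepsilon\geq0$, if there are finite-dimensional C*-algebras $F_i$, c.p.c.\ maps $\psi_i\colon A\to F_i$, and order zero maps $\varphi_i\colon F_i\to A$ such that $(\varphi_i\psi_i(a))_i\approx_\varepsilon ya$ for $a\in\G$. It is \emph{monochrome} if this holds for $\G=A$ and $\varepsilon=0$.
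\end{definition}

A monochrome element is a positive contraction, and taking adjoints shows that it commutes with $A$. Let $(\G_k)$ be an increasing sequence of finite sets with dense linear span, and let $\varepsilon_k\to0$. If $y_k\in A_{\V_k}$ are uniformly bounded and monochrome up to $(\G_k,\varepsilon_k)$, then $(y_k)\in\prod_\omega A_{\V_k}$ is monochrome. By \cite[Proposition 3.2]{WZ2} and \cite[Proposition 4.2]{Wi}, one has $\dn(A)\leq n$ if and only if $1$ is a sum of $n+1$ monochrome elements in some ultrapower.

\subsection{The Jiang--Su algebra}

We will use the following results about the Jiang--Su algebra $\Z$.

\begin{theorem}[\cite{O1,O2}]\label{thm:O}
Let $B$ be a separable C*-algebra.
\begin{enumerate}
\item If $B$ is nuclear, then $\dn(B\otimes\Z)\leq1$.
\item If $\dn(B)<\infty$ and $B$ has no nonzero elementary subquotients, then $\dn(B)\leq1$.
\item If $B$ is nonzero and unital, and $B_\omega\cap B'$ has no characters, then $B\cong B\otimes\Z$.
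\end{enumerate}
\end{theorem}

The next lemma is a variant of a well-known device for matrix algebras; see \cite{KR}.

\begin{lemma}\label{lem:glue}
Let $\zeta_1,\zeta_2$ be order zero maps on $\Z$ with commuting ranges and $\zeta_1(1)+\zeta_2(1)\leq1$. Then there is an order zero map $\zeta\colon\Z\to C^*(\zeta_1(\Z),\zeta_2(\Z))$ with $\zeta(1)=\zeta_1(1)+\zeta_2(1)$.
\end{lemma}

\begin{proof}
Let $J$ consist of the functions $f\in C([0,1],\Z\otimes\Z)$ with $f(0)\in\Z\otimes1$ and $f(1)\in1\otimes\Z$. This algebra is an extension of $\Z$-stable algebras, so it is $\Z$-stable \cite{TW} and contains $\Z$ unitally. Consider the $\Z\otimes\Z$-valued continuous functions on the triangle $\{t_1,t_2\geq0,\ t_1+t_2\leq1\}$ with values in $\Z\otimes1$ for $t_2=0$, in $1\otimes\Z$ for $t_1=0$, and vanishing at the origin. They form a C*-algebra that maps onto $C^*(\zeta_1(\Z),\zeta_2(\Z))$, with $t_i\mapsto\zeta_i(1)$. Sending $f\in J$ to $(t_1+t_2)f(t_2/(t_1+t_2))$ gives an order zero map on $J$, which we restrict to $\Z$.
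\end{proof}

\subsection{Characters}

Given irreducible representations $\pi_i$ of $A$, we call $\Pi=\prod_\U\pi_i$ a \emph{coordinatewise representation} of $A_\U$. The following is an ultrapower form of an argument from \cite{WZ2,RT}.

\begin{lemma}\label{lem:char}
Suppose that $\dn(A)\leq n$. Let $h,x\in A_\U$ be positive contractions with $x\in\her(h)$. The following are equivalent:
\begin{enumerate}
\item every character of $\her(h)$ vanishes at $x$;
\item $\Pi(h)$ has rank at least two for every coordinatewise representation $\Pi$ with $\Pi(x)\neq0$;
\item for every $\varepsilon>0$ there are order zero maps $\theta_0,\dots,\theta_n\colon\M\to\her(h)$ with $x\leq\sum_i\theta_i(1)+\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
A character annihilates the range of any order zero map on $\M$, so (3) implies (1). If $\Pi(h)$ has rank one, then $\Pi$ restricts to a character of $\her(h)$, so (1) implies (2).

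Assume (2), and represent $h$ and $x$ by positive contractions $h_i$ and $x_i$. For small $\gamma>0$ and $\U$-almost every $i$, each irreducible representation $\pi$ in which $(h_i-\gamma)_+$ has rank at most one satisfies $\|\pi(x_i)\|\leq\varepsilon$. Otherwise a diagonal choice of counterexamples would contradict (2). Decreasing $\gamma$, choose a continuous function $0\leq f\leq1$ supported in $(\gamma,1]$ with $f(h)xf(h)\approx_\varepsilon x$. Set $x_i'=f(h_i)x_if(h_i)$ and $B_i=\her((h_i-\gamma)_+)$.

Characters of $B_i$ are at most $\varepsilon$ on $x_i'$, so $(x_i'-\varepsilon)_+$ lies in the commutator ideal of $B_i$. This ideal has no characters and has nuclear dimension at most $n$. By \cite[Proposition 3.4]{WZ2}, it has $(n+1)$-colored approximations whose finite-dimensional algebras have no one-dimensional summands. Such algebras receive unital homomorphisms from $\M$. Approximating $(x_i'-\varepsilon)_+$ within $\varepsilon$, and noting that $\prod_\U B_i\subseteq\her(h)$, we obtain (3) with $3\varepsilon$ in place of $\varepsilon$.
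\end{proof}

\begin{definition}
The \emph{commutative dimension} $\cdim(B)$ of a separable C*-algebra $B$ is the supremum of the covering dimensions of the spaces of characters of its hereditary subalgebras. We set $\cdim(B)=0$ if all these spaces are empty.
\end{definition}

Clearly $\cdim(B)\leq\dn(B)$. If $I$ is an ideal of $B$, then the sum theorem for covering dimension gives $\cdim(B)=\max\{\cdim(I),\cdim(B/I)\}$. In particular, adjoining a unit does not change $\cdim$.

\section{Merging colors}\label{sec:merging}

\subsection{The merging lemma}

A disjoint family of small sets can absorb a disjoint family of much smaller sets. This is the principle behind the sum theorems of dimension theory, and the next lemma is a noncommutative form of it. The idea of using Lin's theorem to carry a color from a quotient into an ideal is due to Brake and Winter \cite{BW}.

\begin{lemma}\label{lem:merge}
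Let $A$ be separable and unital, let $E$ be finite-dimensional, let $\sigma\colon A\to E$ be c.p.c., and let $\theta\colon E\to A$ have order zero. Set $u=\theta(1)$. Let $0<\eta<1$, and let $\G\subseteq A$ be a set of selfadjoint contractions with
\[
ua\approx_{\eta^2}\theta(\sigma(a))\qquad(a\in\G).
\]
If $y\in A_\U$ is monochrome, $r\in A_\U\cap A'$ is positive, and $y+r\leq1$, then $y+ur$ is monochrome up to $(\G,9\eta)$.
\end{lemma}

\begin{proof}
Let $(F_i,\psi_i,\varphi_i)$ witness that $y$ is monochrome. Write $\psi$ and $\varphi$ for the induced maps into and out of $\prod_\U F_i$, set $v=\psi(1)$, and let $\pi$ be the supporting homomorphism of $\varphi$. Multiplying $\varphi(\psi(a))=\varphi(v)a=a\varphi(v)$ by $\pi(x)$ gives
\begin{equation}\label{eq:module}
\varphi(x\psi(a))=\varphi(xv)a\quad\text{and}\quad\varphi(\psi(a)x)=a\varphi(vx)\qquad(a\in A).
\end{equation}
Moreover $\varphi(1)\varphi(\psi(a)\psi(a')-v\psi(aa'))=y^2aa'-y^2aa'=0$, so that $\psi(a)\psi(a')-v\psi(aa')\in\ker\varphi$.

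Discard the simple summands of $F_i$ on which $\varphi_i$ has norm less than $\eta$. Let $F$ be the ultraproduct of what remains, and keep the notation $\varphi,\psi,v$. Then \eqref{eq:module} persists, $\varphi(v)\leq y$, and $\varphi(\psi(a))\approx_\eta ya$ for $a\in\G$. Now $\varphi$ is injective, so $\psi$ has order zero. Write $\psi=v\lambda(\cdot)$, with $\lambda$ the supporting homomorphism. Put $g(t)=\min\{1,t/\eta\}$ and $C=C^*(\theta(E))$.

\emph{Two projections.} Fix matrix units $e^l_{ab}$ for the simple summands of $E$. The elements $v$ and $x_l=\psi(\theta(e^l_{11}))$ commute. By Lin's theorem \cite{Lin}, they lift to commuting positive contractions in the algebras $F_i$. Let $p_l\in F$ be represented by the joint spectral projections of these lifts for the set $\{v>\eta,\ x_l>\eta v\}$. Let $\varpi$ be the supporting homomorphism of $\lambda\circ\theta$. Then $p_l\leq\varpi(e^l_{11})$, and
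\[
\varpi(e^l_{a1})p_l=\psi\big(g(\theta)(e^l_{a1})\big)(vp_l)^{-1}\in F,
\]
where the inverse is taken in $p_lFp_l$. Hence $P=\sum_{l,a}\varpi(e^l_{a1})p_l\varpi(e^l_{1a})$ is a projection in $F$. It commutes with $v$ and $\psi(C)$, and satisfies
\begin{equation}\label{eq:P}
\lambda(u)P\geq\eta P\quad\text{and}\quad(1-P)(v-\eta)_+\lambda((u-\eta)_+)=0.
\end{equation}
Lift $P$ to projections, and $v$ to positive contractions commuting with them. Taking spectral projections of the lifts of $(1-P)v$, we get a projection $Q=(Q_i)\leq1-P$ which commutes with $v$ and satisfies
\[
vQ\geq2\eta Q\quad\text{and}\quad\|v(1-P-Q)\|\leq2\eta.
\]
By \eqref{eq:P} we have $Q\lambda((u-\eta)_+)=0$. Taking $x=(vQ)^{-1}$ in \eqref{eq:module} gives $\varphi(Q)(u-\eta)_+=0$.

\emph{The new color.} Set $y_P=\varphi(Pv)$ and $k=y_P+(u-\eta)_+r$. Then $0\leq k\leq1$ and $k\varphi(Q)=0$. By \eqref{eq:module} and \eqref{eq:P}, both $y_P$ and $k$ commute with $C$ and are fixed by multiplication with $g(u)$. Thus $\Theta=k\,g(\theta)(\cdot)$ is an order zero map on $E$ whose range is orthogonal to $\varphi(QFQ)$.

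Fix $a\in\G$, and put $c=g(\theta)(\sigma(a))\in C$. Since $g(t)/t\leq1/\eta$, the hypothesis gives $g(u)a\approx_\eta c$. Hence $ka\approx_\eta\Theta(\sigma(a))$ and $ay_P\approx_\eta cy_P$. The second relation yields
\[
\varphi(Q\psi(a)P)=\pi(Q)ay_P\approx_\eta\pi(Q)cy_P=\varphi(Q\psi(c)P)=0.
\]
Also $\psi(a)\approx_{4\eta}P\psi(a)+Q\psi(a)Q+Q\psi(a)P$, because $\|v(1-P-Q)\|\leq2\eta$. Therefore $ya\approx_{6\eta}y_Pa+\varphi(Q\psi(a)Q)$, and
\[
(y+ur)a\approx_{8\eta}\Theta(\sigma(a))+\varphi(Q\psi(a)Q).
\]
Finally, replace $\varphi_i$ with $(\varphi_i-\eta)_+$, at the cost of one more $\eta$. The range of $\Theta$ lies in the ultraproduct of the annihilators of $(\varphi_i(Q_i)-\eta)_+$, so $\Theta$ lifts to order zero maps $\Theta_i$ into these annihilators. The maps $\Theta_i\oplus(\varphi_i-\eta)_+$ have order zero on $E\oplus Q_iF_iQ_i$. Together with $a\mapsto(\sigma(a),Q_i\psi_i(a)Q_i)$, they are as required.
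\end{proof}

\subsection{Extensions with quotient of type I}

\begin{proposition}\label{prop:ext}
If $I$ is an ideal in a separable C*-algebra $A$, then $\dn(A)\leq\max\{\dn(I),\dr(A/I)\}$.
\end{proposition}

\begin{proof}
We can assume that $A$ is unital, that $I\neq A$, and that the maximum $m$ is finite. Fix a finite set $\G$ of positive contractions and $0<\eta<1$. By \cite[Lemma 3.1]{KW}, a good enough decomposition rank approximation of $A/I$ provides c.p.c.\ maps $\sigma_j\colon A\to E_j$ and order zero maps $\theta_j\colon E_j\to A/I$, for $0\leq j\leq m$, such that in $A/I$
\[
\Big\|\sum_j\theta_j(1)-1\Big\|<\eta^2\quad\text{and}\quad\|\theta_j(1)a-\theta_j(\sigma_j(a))\|<\eta^2\qquad(a\in\G).
\]
Lift $\theta_j$ to $A$, compress it by $(1-e_k)^{1/2}$ for a late member of a quasicentral approximate unit $(e_k)$ of $I$, and perturb the result to an order zero map. The second inequality then holds in $A$, and the first one holds modulo $I$.

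Let $e=(e_k)\in A_\omega\cap A'$. Write $1$ as a sum of $m+1$ monochrome elements $y_j'$ for the algebra $I+\mathbb C1$, in an ultrapower along $\V$. Regard them as constant sequences in $(A_\V)_\omega$. Then $y_j=ey_j'$ is monochrome for $A$, as one sees by precomposing with $a\mapsto e_k^{1/2}ae_k^{1/2}$. By Lemma \ref{lem:merge}, the elements $y_j+\theta_j(1)(1-e)$ are monochrome up to $(\G,9\eta)$. Their sum is within $\eta^2$ of $1$.
\end{proof}

\begin{theorem}\label{thm:typeI}
Let $I$ be an ideal in a separable C*-algebra $A$, and suppose that $A/I$ is of type I. Then
\[
\dn(A)=\max\{\dn(I),\cdim(A/I)\}.
\]
In particular, $\dn(A)=\cdim(A)$ when $A$ is of type I.
\end{theorem}

\begin{proof}
Only the inequality $\leq$ needs proof. Choose a composition series from $I$ to $A$ whose successive quotients have continuous trace. The spectrum of such a quotient is covered by countably many open sets, each of which is the spectrum of a commutative hereditary subalgebra. So it has dimension at most $\cdim(A/I)$, and this bounds the decomposition rank of the quotient by \cite[Section 3]{KW}. Now use transfinite induction, applying Proposition \ref{prop:ext} at successor stages and passing to inductive limits at limit stages.
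\end{proof}

For instance, every extension of $C(\mathbb T)$ by $C(\mathbb T)\otimes\mathbb K$ has nuclear dimension one. This covers the first of the two graph algebras left open in the introduction of \cite{EFS}.

\section{Commutative dimension and nuclear dimension}\label{sec:cdim}

In the first two subsections we fix a separable unital C*-algebra $A$ with $n=\dn(A)<\infty$, and we set $m=\cdim(A)$. We will write $1$ as a sum of $m+1$ monochrome elements and an element $\zeta(1)$, where $\zeta$ is an order zero map from $\Z$ into the commutant of $A$. The monochrome elements cover the characters of many hereditary subalgebras, one subalgebra at a time. What is left over has no characters, and this eventually produces $\zeta$.

\subsection{Moves}

\begin{definition}\label{def:move}
A \emph{move} is a pair $(\zeta,w)$ as follows. The map $\zeta\colon\Z\to A_\omega\cap A'$ has order zero; we write $\tau=\zeta(1)$ and $\rho=1-\tau$. The element $w\in A_\omega\cap A'$ commutes with $\zeta(\Z)$ and satisfies $0\leq w\leq\rho$. Furthermore, suppose that for every $k\in\mathbb N$ we are given monochrome elements $y_{0,k},\dots,y_{m,k}\in A_\V$ and a positive $r_k\in A_\V\cap A'$ with $\sum_jy_{j,k}+r_k\leq1$. Let $y_j$ and $r$ be the corresponding elements of $(A_\V)_\omega$. We require that
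\[
\rho\sum_jy_j+(\rho-w)r
\]
be a sum of $m+1$ monochrome elements.
\end{definition}

\begin{proposition}\label{prop:move}
For every positive contraction $b\in A$ there is a move $(\zeta,w)$ such that:
\begin{enumerate}
\item $\tau(b-\frac25)_+=0$;
\item if $\Pi$ is a coordinatewise representation of $A_\omega$ with $\Pi(w(b-\frac34)_+)\neq0$, then $\Pi(\tau)$ and $\Pi((\frac14-b)_+)$ vanish on a common two-dimensional subspace.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be the space of characters of $B=\her((b-\frac12)_+)$, so that $\dim X\leq m$. Let $J$ and $J_0$ be the ideals of $A$ generated by $B$ and by its commutator ideal. Then $\K=J/J_0$ contains $C_0(X)$ as a full hereditary subalgebra, so it has continuous trace and spectrum $X$. For $x\in X$, let $\pi_x$ be the corresponding irreducible representation of $A$, on $\mathcal H_x$. These are exactly the irreducible representations in which $(b-\frac12)_+$ has rank one. We have $\pi_x(\K)=\mathbb K(\mathcal H_x)$, and $x\mapsto\|\pi_x(c)\|$ is continuous for $c\in\K$.

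Fix finite sets of selfadjoint contractions $\G\subseteq A$ and $\Z_0\subseteq\Z$, both containing $1$. Below, $a$ ranges in $\G$ and $z,z'$ range in $\Z_0$. The symbol $\approx$ denotes an error that tends to zero with the tolerances in use, at a universal rate.

Let $c\in\K$ be a positive contraction, let $\varepsilon>0$, and let $\zeta\colon\Z\to\K$ be c.p.c., with $\tau=\zeta(1)$ and $\rho=1-\tau$. Call an element \emph{small at $x$} if its image under $\pi_x$ has norm less than $\varepsilon$. We say that $\zeta$ is \emph{admissible at $x$} if
\[
\zeta(z)\zeta(z')-\tau\zeta(zz'),\qquad[\zeta(z),a],\qquad\tau c,\qquad\tau(b-\tfrac25)_+
\]
are small at $x$. We say that $\zeta$ \emph{settles $x$} if there is $p\in\K$ such that $\pi_x(p)$ is a projection and one of the following holds:
\begin{itemize}
\item[(A)] $(1-p)c$, $[p,\tau]$, $[p\rho,a]$, and $[p\rho,\zeta(z)]$ are small at $x$;
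\item[(B)] $\pi_x(p)$ has rank two, and $pc$, $p\tau$, and $p(\frac14-b)_+$ are small at $x$.
\end{itemize}
Since $p$ can be chosen to be a projection of constant rank near $x$, all these conditions are open in $x$.

\emph{Step 1. For all $c$, $\varepsilon$, and $x$, some $\zeta$ is admissible at $x$ and settles $x$.}
If the spectral projection of $\pi_x(b)$ for $(\frac14,1]$ has infinite rank, then $\zeta=0$ satisfies (B), because $\pi_x(c)$ is compact. If $\mathcal H_x$ is finite-dimensional, then $\zeta=0$ satisfies (A) with $\pi_x(p)=1$.

In the remaining case, $\mathcal H_x$ is infinite-dimensional and $\pi_x((b-\frac25)_+)$ is compact. Let $\iota$ be the inclusion into the Calkin algebra of the image of $\pi_x(A)$. This image is nuclear, so there is a unital extension $\iota'$ such that $\iota\oplus\iota'$ is unitally trivial. By Voiculescu's theorem, $\iota$ is unitarily equivalent to $\iota\oplus\iota\oplus\iota'$; see \cite[Chapter 3]{HR}. So the relative commutant of $\iota$ contains two isometries with orthogonal ranges. It therefore contains unital copies of $\mathcal O_\infty$ and of $\Z$. Lift the latter to a unital completely positive map $\Lambda\colon\Z\to\mathbb B(\mathcal H_x)$.

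Let $(e_k)$ be an approximate unit of $\mathbb K(\mathcal H_x)$ consisting of finite rank operators, quasicentral for $\pi_x(A)$ and $\Lambda(\Z)$, with $e_{k+1}e_k=e_k$. Put
\[
\zeta=(e_{k+1}-e_k)^{1/2}\Lambda(\cdot)(e_{k+1}-e_k)^{1/2},
\]
and let $p$ be the support projection of $e_k$. Then $p$ commutes with $\tau$, and $p\rho=e_k$. Since $e_{k+1}-e_k\to0$ strongly, admissibility and (A) hold for large $k$. It remains to lift $p$ and $\zeta$ to $\K$, the latter by the Choi--Effros theorem.

\emph{Step 2. For all $c$, $\varepsilon$, and compact $X'\subseteq X$, some $\zeta$ is admissible everywhere and settles every point of $X'$.}
We use induction on $\dim X'$, starting with $\zeta=0$ for the empty set. Let $\varepsilon'$ be much smaller than $\varepsilon$. By Step 1, there are open sets $O_1,\dots,O_s$ covering $X'$, and pairs $(\zeta_i,p_i)$ that are admissible at and settle all points of $O_i$, with respect to $(c,\varepsilon')$. Choose pairwise disjoint relatively open sets $V_i\subseteq O_i\cap X'$ such that $X''=X'\setminus\bigcup_iV_i$ has smaller dimension than $X'$. Choose a positive contraction $c'\in\K$ which acts as a unit, up to $\varepsilon'$, on $c$ and on all $p_i$ and $\zeta_i(z)$.

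By induction, there is an everywhere admissible $\zeta'$ that settles all points of an open set $O\supseteq X''$, with respect to $(c',\varepsilon')$. The sets $V_i\setminus O$ are compact and pairwise disjoint. Pick functions $0\leq f_i\leq1$ in $C_c(O_i)$, with disjoint supports, equal to $1$ on $V_i\setminus O$. Set $\zeta''=\sum_if_i\zeta_i$ and $\zeta=\zeta'+\zeta''$. Since $\tau'c'\approx0$, the two summands are approximately orthogonal. So $\zeta$ is admissible everywhere, after multiplication by a scalar close to $1$ to make it contractive.

At a point of $V_i\setminus O$ we have $\zeta''=\zeta_i$ and $p_i\zeta'(z)\approx0$, so $p_i$ still satisfies (A) or (B). At a point of $O$, let $p$ be the element associated with $\zeta'$. In case (B) we have $pc'\approx0$, hence $pc\approx0$ and $p\tau''\approx0$. In case (A), both $p$ and $p\rho'$ act approximately as units on $c$ and on $\zeta''(z)$, and $p\rho\approx p\rho'-\tau''$. This gives (A) for $\zeta$.

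\emph{Step 3. The colors.}
Apply Step 2 to $c=(b-\frac34)_+$ and to the compact set $X_0=\{x:\|\pi_x(b)\|\geq\frac34\}$. Let $X_1$ be the compact set of points of $X_0$ where (B) fails. Write $a^\rho=\rho^{1/2}a\rho^{1/2}$.

For $x\in X_1$, take $p$ as in (A). Let $E_x$ be the algebra of operators on the range of $\pi_x(p)$, let $\sigma_x\colon A\to E_x$ be the compression of $\pi_x$, and let $\iota_x\colon E_x\to\K$ be an order zero lift of the inclusion. At $x$ we have $pa^\rho\approx ap\rho$, and hence $pa^\rho\approx pa^\rho p$. So, in a neighborhood of $x$, the element $\iota_x(1)$ satisfies the inequalities in (A), and $\iota_x(1)a^\rho\approx\iota_x(\sigma_x(a^\rho))$.

Since $\dim X_1\leq m$, there are $m+1$ finite families of functions in $C_c(X)_+$ with the following properties. Supports are disjoint within each family, each function $f$ is supported in the neighborhood of some point $x_f$, and the sum of all the functions is at most $1$ and equals $1$ on $X_1$. Summing over the $j$-th family, let $\theta_j=\bigoplus_ff\iota_{x_f}$ and $\sigma_j=\bigoplus_f\sigma_{x_f}$. Then $\theta_j$ has order zero. With $u_j=\theta_j(1)$, we have $\sum_ju_j\leq1$ and
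\begin{equation}\label{eq:sharp}
u_ja^\rho\approx\theta_j(\sigma_j(a^\rho)),\qquad[u_j,\rho]\approx0,\qquad[u_j\rho,\zeta(z)]\approx0.
\end{equation}
Moreover, $w=\rho-\sum_ju_j\rho$ satisfies $wc\approx0$ on $X_1$.

\emph{Step 4. Lifting.}
Lift $\zeta$ to a c.p.c.\ map and $\theta_j$ to an order zero map, with values in $J$. Let $e,e'$ be late members of a quasicentral approximate unit of $J_0$, with $e'e=e$. Compress $\zeta$ by $(1-e)^{1/2}$, compress $\theta_j$ by $(1-e')^{1/2}$, and perturb the latter to an order zero map. Because $(1-e')(1-e)=1-e'$, the relations \eqref{eq:sharp}, the inequality $\sum_ju_j\leq1$, and admissibility now hold approximately in $A$. The images under the $\pi_x$ change only by the perturbation.

Carry this out along a sequence of finite sets $\G$ and $\Z_0$ with dense union among the selfadjoint contractions, and of tolerances tending to zero. We obtain an order zero map $\zeta\colon\Z\to A_\omega\cap A'$ and elements $u_j\in A_\omega$ for which \eqref{eq:sharp} and (1) hold exactly. Taking adjoints in \eqref{eq:sharp} shows that $u_j\rho$ commutes with $A$. So $w=\rho-\sum_ju_j\rho$ commutes with $A$ and $\zeta(\Z)$, and $0\leq w\leq\rho$. Given $y_j$ and $r$ as in Definition \ref{def:move}, apply Lemma \ref{lem:merge} in each coordinate to the elements $a^\rho$. It shows that $\rho(y_j+u_jr)$ is monochrome. Summing over $j$, we see that $(\zeta,w)$ is a move.

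Finally, let $\Pi=\prod_\omega\pi_k$ be as in (2). If $\pi_k((b-\frac12)_+)$ has rank at least two for almost all $k$, then (2) follows from (1). Otherwise, for almost all $k$, we have $\pi_k=\pi_x$ for a point $x$ of $X_0$ outside the $k$-th set $X_1$, and (2) follows from (B).
\end{proof}

\subsection{Configurations}

Set $\nu=12(n+1)^2+2$. Let $D$ be the universal unital C*-algebra generated by the ranges of order zero maps $\Theta_1,\dots,\Theta_\nu$ on $\M$, subject to $\sum_i\Theta_i(1)\geq1$. It is nonzero and separable, and it has no characters. Tensor powers of $D$ are maximal, and $D^{\otimes0}=\mathbb C$.

\begin{definition}
A \emph{configuration of depth $q$} consists of monochrome elements $y_0,\dots,y_m$ in some ultrapower $A_\V$, and order zero maps $\zeta\colon\Z\to A_\V\cap A'$ and $\kappa\colon D^{\otimes q}\to A_\V\cap A'$ with commuting ranges, such that
\[
\sum_jy_j+\zeta(1)+\kappa(1)=1.
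\]
\end{definition}

\begin{proposition}\label{prop:config}
There exist configurations of every depth.
\end{proposition}

\begin{proof}
In depth zero, take $y_j=0$, $\zeta=0$, and $\kappa(1)=1$. Suppose that $(y_j',\zeta',\kappa')$ is a configuration of depth $q$ in $A_\V$.

Fix a finite set $\G\subseteq A$ of selfadjoint contractions and an integer $N\geq2$, and put $\delta=1/N$. For $p\geq0$, let $g_p$ be the trapezoidal function which equals $1$ on $[-p\delta,p\delta]$ and is nonzero exactly on $(-(p+1)\delta,(p+1)\delta)$. Let $\beta$ equal $0$ on $[0,\delta/2]$, equal $1$ on $[\delta,1]$, and be linear in between. Since $\dn(A)\leq n$, there are c.p.c.\ maps $\psi_j\colon A\to F_j$ and order zero maps $\varphi_j\colon F_j\to A$, for $0\leq j\leq n$, with $F_j$ finite-dimensional, such that the elements $v_j=\psi_j(1)$ satisfy
\begin{equation}\label{eq:coarse}
\sum_j\varphi_j(v_j)\approx_{\delta^2}1\quad\text{and}\quad\varphi_j(v_j)a\approx_{\delta^2}\varphi_j(\psi_j(a))\qquad(a\in\G).
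\end{equation}
Index the simple summands of $F_j$ by a set $L_j$, with matrix units $e^l_{ab}$. Put $L=\bigsqcup_jL_j$ and $b_l=\varphi_j(e^l_{11})$ for $l\in L_j$.

\emph{Step 1. A sequence of moves.}
Enumerate the triples $(s,l,k)\in\{1,\dots,N\}\times L\times\{0,\dots,N\}$ as $t=1,\dots,T$, in such a way that $s$ is nondecreasing. Let $R_s$ be the set of those $t$ with first entry $s$. Let $A_t$ be the ultrapower of $A$ over $\mathbb N^t$ given by iterated limits along $\omega$, with the last coordinate innermost. Thus $A=A_0\subseteq A_1\subseteq\dots\subseteq A_T$.

We construct $\zeta_t$ and $w_t$ in $A_t$ by recursion, using the notation $\tau_t=\zeta_t(1)$, $\rho_t=1-\tau_t$, and
\[
W_s=\delta\sum_{s'\leq s}\ \prod_{t\in R_{s'}}w_t,\qquad\tau_{<t}=1-\prod_{t'<t}\rho_{t'},\qquad\tau_{>t}=1-\prod_{t'>t}\rho_{t'}.
\]
For $t=(s,l,k)$, represent the element
\[
c_t=\beta(b_l)\,g_1(W_{s-1}-k\delta)\,g_1(\tau_{<t})\in A_{t-1}
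\]
by a family of positive contractions, and apply Proposition \ref{prop:move} to each of them. This defines $\zeta_t$ and $w_t$, which commute with $A_{t-1}$. In particular, all the $w_t$ and $\tau_t$ commute with each other and with $A$. Put
\[
h_t=c_t\,g_0(\tau_t)\quad\text{and}\quad x_t=w_t(c_t-\tfrac34)_+.
\]
Proposition \ref{prop:move} shows that $x_t\in\her(h_t)$ and that condition (2) of Lemma \ref{lem:char} holds. Hence every character of the hereditary subalgebra of $A_t$ generated by $h_t$ vanishes at $x_t$.

\emph{Step 2. The remainder has no characters.}
Put $W=W_N$, $\rho=\prod_t\rho_t$, and $\tau=1-\rho$. For $l\in L$ and $1\leq k\leq N$, set
\[
h_{l,k}=\beta(b_l)\,g_5(W-k\delta)\,g_5(\tau)\quad\text{and}\quad x_{l,k}=(b_l-\delta)_+\,g_0(W-k\delta)\,g_0(\tau).
\]
We claim that every character $\chi$ of $\her(h_{l,k})\subseteq A_T$ vanishes at $x_{l,k}$. Suppose otherwise. Let $C$ be the commutative unital C*-algebra generated by $b_l$ and all $w_t$ and $\tau_t$. It multiplies $\her(h_{l,k})$, so $\chi$ induces a character of $C$. We have
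\[
\chi(b_l)>\delta,\qquad|\chi(W)-k\delta|<\delta,\qquad\chi(\tau)<\delta.
\]
As $\chi(W)>0$, there is $s$ such that $\chi(w_t)>0$ for every $t\in R_s$. Choose $k'$ with $|\chi(W_{s-1})-k'\delta|\leq\delta$, and let $t=(s,l,k')$. Then $\chi(c_t)=1$, and so $\chi(x_t)>0$. The element
\[
f=g_0\big(W-W_s-\chi(W-W_s)\big)\,g_0\big(\tau_{>t}-\chi(\tau_{>t})\big)\in C
\]
commutes with $A_t$, and $\chi(f)=1$.

Consider a point of the spectrum of $C$ where $fh_t\neq0$. There the functions $W_{s-1}$, $W_s-W_{s-1}$, and $W-W_s$ differ from their values at $\chi$ by at most $3\delta$, $\delta$, and $\delta$ respectively, so $|W-k\delta|<6\delta$. Also $\tau\leq\tau_{<t}+\tau_t+\tau_{>t}<5\delta$ and $\beta(b_l)\neq0$. So $h_{l,k}\neq0$ at this point. It follows that $f\,\overline{h_tA_th_t}\subseteq\her(h_{l,k})$. Then $c\mapsto\chi(fc)$ is a character of $\overline{h_tA_th_t}$ that does not vanish at $x_t$. This contradicts Step 1, and proves the claim.

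By Lemma \ref{lem:char}, there are order zero maps $\theta_{l,k,i}\colon\M\to\her(h_{l,k})$, for $0\leq i\leq n$, with
\begin{equation}\label{eq:cover}
x_{l,k}\leq\sum_i\theta_{l,k,i}(1)+\delta^2.
\end{equation}

\emph{Step 3. Approximately central order zero maps.}
Put
\[
w=\delta\sum_{s=1}^N\ \prod_{t\in R_s}w_t\prod_{t\notin R_s}\rho_t,\qquad\text{so that}\quad0\leq W-w\leq\tau.
\]
Apply Lemma \ref{lem:glue} repeatedly to the maps $(1-\tau_{<t})\zeta_t$. We obtain an order zero map $\zeta_0$ on $\Z\cong\Z\otimes\Z$ with $\zeta_0(1)=\tau$, whose range commutes with $A$ and $w$. Let $\zeta^{(1)}$ and $\zeta^{(2)}$ be its restrictions to the two tensor factors.

Let $\pi_j$ be the supporting homomorphism of $\varphi_j$. For $l\in L_j$ and $c\in\her(\beta(b_l))\subseteq A_T$, put $\widehat c=\sum_a\pi_j(e^l_{a1})c\pi_j(e^l_{1a})$. The map $c\mapsto\widehat c$ is a homomorphism which respects multiplication by $W$ and by $\tau$. Its range commutes with $\pi_j(F_j)$, and lies under the spectral projection of $\varphi_j(1)$ for $[\delta/2,1]$. For $0\leq i,j\leq n$ and each residue class $k_0$ modulo $12$, define $\Theta\colon\M\to A_T$ by
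\[
\Theta(x)=\pi_j(v_j)\,c_x,\qquad\text{where}\quad c_x=\sum_{l\in L_j}\ \sum_{k\equiv k_0}\widehat{\theta_{l,k,i}(x)}.
\]
The summands have pairwise orthogonal ranges, so $\Theta$ has order zero.

Let $x$ be a contraction and $a\in\G$. By \eqref{eq:coarse}, both $\Theta(x)a$ and $a\Theta(x)$ are within $2\delta$ of $c_x\pi_j(\psi_j(a))$. From the supports of the $h_{l,k}$ we get $\|[\Theta(x),W]\|\leq12\delta$, and both $\tau\Theta(x)$ and $\Theta(x)\tau$ have norm at most $6\delta$. So $\Theta(x)$ commutes up to $24\delta$ with $\G$, with $w$, and with $\zeta^{(1)}(z)$ for all contractions $z$. Summing \eqref{eq:cover} over $l$ and $k$ and using \eqref{eq:coarse}, these $12(n+1)^2$ maps satisfy
\[
\sum\Theta(1)\geq(1-g_0(W))\,g_0(\tau)-3(n+1)\delta.
\]

Since $\Z$ contains the dimension drop algebra $Z_{2,3}$ unitally, there are two order zero maps $\M\to\Z$ whose values at $1$ add up to $1$. Composing them with $(1-g_0)(\zeta^{(2)})$ gives two more order zero maps. They commute with $A$, $w$, and $\zeta^{(1)}(\Z)$, and their values at $1$ add up to $1-g_0(\tau)$. Altogether we have $\nu$ maps $\Theta_i$. Since $wg_0(W)\leq\delta$, they satisfy
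\begin{equation}\label{eq:S}
w^{1/2}\Big(\sum_{i=1}^\nu\Theta_i(1)\Big)w^{1/2}\geq w-(3n+4)\delta.
\end{equation}

\emph{Step 4. The monochrome elements.}
Adjoin one more coordinate, innermost and governed by $\V$. Place the given configuration in it, so that it commutes with $A_T$. Start with $y_j=y_j'$ and with $r_s=\delta\kappa'(1)$ for $1\leq s\leq N$. For $t=T,T-1,\dots,1$, do the following, where $t\in R_s$. For each value of the first $t-1$ coordinates, use Definition \ref{def:move} to replace $y_0,\dots,y_m$ with monochrome elements whose sum is $\rho_t\sum_jy_j+(\rho_t-w_t)r_s$. Replace $r_s$ with $w_tr_s$, and $r_{s'}$ with $\rho_tr_{s'}$ for $s'\neq s$.

This multiplies $\sum_jy_j+\sum_sr_s$ by $\rho_t$. So the sum stays below $1$, and the next move applies. At the end $\sum_sr_s=w\kappa'(1)$, and hence
\begin{equation}\label{eq:Y}
\sum_jy_j=\rho(1-\zeta'(1))-w\kappa'(1).
\end{equation}

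\emph{Step 5. The limit.}
Take the ultraproduct of these data as $\G$ increases to a dense set of selfadjoint contractions and $N\to\infty$. The $y_j$ remain monochrome, and \eqref{eq:Y} holds. The $\Theta_i$ now commute exactly with $A$, $w$, and the ranges of $\zeta^{(1)}$, $\zeta'$, and $\kappa'$. By \eqref{eq:S}, their images in the multiplier algebra of the ideal generated by $w$ in $C^*(w,\Theta_i(\M):i\leq\nu)$ satisfy the relations of $D$. Multiplying by $w$, we get an order zero map $\kappa_w$ on $D$ with $\kappa_w(1)=w$.

Define $\kappa$ on $D\otimes D^{\otimes q}$ by $\kappa(x\otimes x')=\kappa_w(x)\kappa'(x')$. Let $\zeta$ be obtained from $\zeta^{(1)}$ and $\rho\zeta'$ by Lemma \ref{lem:glue}. The ranges of $\zeta$ and $\kappa$ commute, and $\zeta(1)+\kappa(1)=\tau+\rho\zeta'(1)+w\kappa'(1)$. In view of \eqref{eq:Y}, this is a configuration of depth $q+1$.
\end{proof}

\subsection{The estimate}

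\begin{theorem}\label{thm:cdim}
If $A$ is a separable C*-algebra of finite nuclear dimension, then
\[
\cdim(A)\leq\dn(A)\leq\cdim(A)+2.
\]
\end{theorem}

\begin{proof}
We can assume that $A$ is unital. The ultraproduct of configurations of depths $1,2,\dots$ yields monochrome elements $y_0,\dots,y_m$ and commuting order zero maps $\zeta$ on $\Z$ and $\kappa$ on $D^{\otimes\infty}$, in the commutant of $A$, with $\sum_jy_j+\zeta(1)+\kappa(1)=1$.

The tensor factors give a unital homomorphism from $D$ into the central sequence algebra of $D^{\otimes\infty}$, which therefore has no characters. By part (3) of Theorem \ref{thm:O}, the algebra $D^{\otimes\infty}$ contains $\Z$ unitally. So Lemma \ref{lem:glue} gives an order zero map $\xi$ from $\Z$ into the commutant of $A$ with $\sum_jy_j+\xi(1)=1$.

The map $a\otimes z\mapsto a\xi(z)$ has order zero on $A\otimes\Z$, and $\dn(A\otimes\Z)\leq1$ by part (1) of Theorem \ref{thm:O}. Composing and lifting, we obtain arbitrarily good two-colored approximations of $a\mapsto a\xi(1)$. Thus $m+3$ colors suffice for the identity map of $A$.
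\end{proof}

Finiteness of nuclear dimension passes to extensions, and $\cdim$ of an extension is the maximum of $\cdim$ of the ideal and of the quotient. This gives the following.

\begin{corollary}
If $I$ is an ideal in a separable C*-algebra $A$, then $\dn(A)\leq\max\{\dn(I),\dn(A/I)\}+2$.
\end{corollary}

\section{Rokhlin dimension}\label{sec:rokhlin}

Let $G$ be a second countable reduced compact quantum group, and let $\alpha\colon A\to C(G)\otimes A$ be an action on a separable C*-algebra. The equivariant ultrapower $\prod^G_\omega A\subseteq A_\omega$ is the closed span of the ultrapowers of the spectral subspaces. Its fixed point algebra is $(A^\alpha)_\omega$. Give $C(G)\otimes A$ the action $\Delta\otimes\mathrm{id}$, and regard it as an $A$-bimodule through $\alpha$. By definition \cite[Section 6]{GKL}, $\dR(A,\alpha)\leq d$ when there are equivariant order zero $A$-bimodule maps
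\[
\Psi_0,\dots,\Psi_d\colon C(G)\otimes A\to\textstyle\prod^G_\omega A
\]
whose sum is contractive and sends $\alpha(a)$ to $a$. It is proved there that such an action is free and satisfies \eqref{eq:product}. Recall that $G$ is a \emph{compact matrix quantum group} if $C(G)$ is generated by the coefficients of one finite-dimensional unitary representation.

\subsection{Free actions on spaces}

For a compact group $K$ acting on a compact space $X$, Rokhlin dimension at most $d$ amounts to the existence of equivariant order zero maps
\begin{equation}\label{eq:towers}
\varphi_0,\dots,\varphi_d\colon C(K)\to\textstyle\prod^K_\omega C(X)\quad\text{with}\quad\sum_i\varphi_i(1)=1.
\end{equation}
As in \cite{HP,GHS}, we encode such maps by a join.

\begin{proposition}\label{prop:spaces}
Let a compact metrizable group $K$ act freely on a compact metrizable space $X$, with Rokhlin dimension at most $d$. Suppose that $Y=X/K$ is finite-dimensional. Then $\dim Y\leq\dim X+d$. If $K$ is a Lie group, then $\dim Y\leq\dim X$.
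\end{proposition}

\begin{proof}
We can assume that $\dim X<\infty$. If $K$ is a Lie group, then $X\to Y$ has local sections by Gleason's theorem \cite{Gl}, and the assertion follows. In general, let $K_0$ be the identity component of $K$, and set $P=K/K_0$ and $X_0=X/K_0$. We first show that
\begin{equation}\label{eq:K0}
\dim X_0\leq\dim X+1.
\end{equation}
The map $X_0\to Y$ has zero-dimensional fibers, so $X_0$ is finite-dimensional. By the theorems of Alexandroff and Bockstein \cite{Dr}, there is a field $\mathbb F$ such that the cohomological dimension $q=\dim_{\mathbb F}X_0$ is at least $\dim X_0-1$. Choose an open set $U\subseteq X_0$ with $H^q_c(U;\mathbb F)\neq0$. Since $K_0$ embeds in $X$, there is a largest $k\geq0$ with $H^k(K_0;\mathbb F)\neq0$.

Write $K_0$ as an inverse limit of connected Lie groups $K_0/H$. The maps $X/H\to X_0$ are locally trivial principal bundles with connected structure group, so their Leray sheaves are constant. By continuity of \v Cech cohomology, the Leray sheaves of $p\colon X\to X_0$ are constant with stalks $H^*(K_0;\mathbb F)$. In the Leray spectral sequence over $U$ with compact supports, the corner term $H^q_c(U;\mathbb F)\otimes H^k(K_0;\mathbb F)$ is nonzero and survives. Thus $H^{q+k}_c(p^{-1}(U);\mathbb F)\neq0$. Hence $q\leq\dim X$, which proves \eqref{eq:K0}.

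Now let $J=P*\dots*P*K$ be the join of $d$ copies of $P$ and one copy of $K$, with barycentric coordinates $t_0,\dots,t_d$. Set $\Omega=(X\times J)/K$. Restrict the maps $\varphi_0,\dots,\varphi_{d-1}$ of \eqref{eq:towers} to $C(P)$. Together with $\varphi_d$, they define a unital equivariant homomorphism $C(J)\to\prod^K_\omega C(X)$. Multiplying by $C(X)$ and passing to fixed points gives a homomorphism $C(\Omega)\to C(Y)_\omega$ that extends the diagonal embedding of $C(Y)$. Composing it with colored approximations of $C(\Omega)$ and lifting, we get $\dim Y\leq\dim\Omega$.

The open subset $\{t_d>0\}$ of $\Omega$ is the product of $X$ with the open cone over the join of $d$ copies of $P$. So it has dimension at most $\dim X+d$. Its complement is covered by the $d$ relatively open sets $\{t_i>0\}$. Each of these is the product of $X_0$ with the open cone over the join of $d-1$ copies of $P$. By \eqref{eq:K0}, these sets also have dimension at most $\dim X+d$. The sum theorem gives $\dim\Omega\leq\dim X+d$.
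\end{proof}

\subsection{Characters of fixed point algebras}

The characters of $C(G)$ form a closed subsemigroup $K$ of the compact group of $*$-characters of the Hopf $*$-algebra $\mathcal O(G)$. So $K$ is either empty or a compact metrizable group. In the latter case it is a Lie group if $G$ is a compact matrix quantum group.

\begin{proposition}\label{prop:fixed}
Suppose that $\dn(A)$ and $d=\dR(A,\alpha)$ are finite. Then $\cdim(A^\alpha)\leq\cdim(A)+d$. If $G$ is a compact matrix quantum group, then $\cdim(A^\alpha)\leq\cdim(A)$. If no hereditary subalgebra of $A$ has a character, then the same is true for $A^\alpha$.
\end{proposition}

\begin{proof}
Let $B_0\subseteq A^\alpha$ be hereditary, and let $Y$ be a nonempty compact set of characters of $B_0$. By \eqref{eq:product}, $Y$ is finite-dimensional. Fix a positive contraction $b\in B_0$ equal to $1$ on $Y$. The hereditary subalgebra $A_0=\overline{B_0AB_0}$ is invariant. Let $X$ be the compact space of characters of $A_0$ whose restriction to $B_0$ lies in $Y$. The bimodule property shows that $\Psi_i$ maps $C(G)\otimes A_0$ into $(A_0)_\omega$. Together with equivariance, it shows that $\Psi_i$ maps $1\otimes A_0$ into $(B_0)_\omega$. We will use that an order zero functional is a multiple of a character.

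Let $y\in Y$, and extend it to $(B_0)_\omega$ by taking limits. Since $\sum_i\Psi_i(1\otimes b)=b$, there is $i$ with $t=y(\Psi_i(1\otimes b))>0$. The functional $y\circ\Psi_i(1\otimes\cdot)$ is a multiple of a character $s$ of $A_0$, and the bimodule property gives $s|_{B_0}=y$. So $X\to Y$ is onto, which already proves the last assertion.

Let $\chi\in X$ be any point above $y$. Then $\chi\circ\Psi_i=t\,(g\otimes s)$ on $C(G)\otimes A_0$, for some $g\in K$. In particular $K$ is nonempty, and it acts on $X$ by $g\cdot\chi=(g\otimes\chi)\circ\alpha$, preserving the fibers of $X\to Y$. For $a\in A_0$ we have
\[
t\chi(a)=\chi\big(a\Psi_i(1\otimes b)\big)=\chi\big(\Psi_i(\alpha(a)(1\otimes b))\big)=t\,(g\cdot s)(a).
\]
So each fiber is a single orbit, and $Y=X/K$.

For $f\in C(G)$, let $\varphi_i(f)$ be the image of $\Psi_i(f\otimes b)$ in $C(X)_\omega$. Sequences in $X$ define characters of $C(X)_\omega$, and these determine the norm. As above, the composite of $\varphi_i$ with such a character is a multiple of an element of $K$. Hence $\varphi_i$ has order zero and factors through $C(K)$. It is $K$-equivariant because $\Psi_i$ is $G$-equivariant, and $\sum_i\varphi_i(1)=1$. Thus we have maps as in \eqref{eq:towers}.

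The action on $X$ is free. Indeed, if $\chi\circ\varphi_i$ is a nonzero multiple of $g$ and $g'\cdot\chi=\chi$, then equivariance gives $g'g=g$. Since $\dim X\leq\cdim(A)$, Proposition \ref{prop:spaces} bounds $\dim Y$ as required. The space of characters of $B_0$ is a countable union of compact sets such as $Y$, so the sum theorem completes the proof.
\end{proof}

\subsection{Nuclear dimension of fixed point algebras and crossed products}

\begin{theorem}\label{thm:main}
Let $G$ be a second countable compact quantum group, and let $(A,\alpha)$ be a separable $G$-C*-algebra. Suppose that $n=\dn(A)$ and $d=\dR(A,\alpha)$ are finite. Then
\[
\dn(G\ltimes_\alpha A)=\dn(A^\alpha)\leq n+d+2.
\]
Furthermore:
\begin{enumerate}
\item if $G$ is a compact matrix quantum group, then $\dn(A^\alpha)\leq n+2$;
\item if $A$ is of type I, then $\dn(A^\alpha)\leq n+d$, and $\dn(A^\alpha)\leq n$ if in addition $G$ is a compact matrix quantum group;
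\item if $A$ has no nonzero elementary subquotients, then $\dn(A^\alpha)\leq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The action is free, hence saturated by \cite{DY}. So $G\ltimes_\alpha A$ and $A^\alpha$ are Morita equivalent, and they have the same nuclear dimension. This dimension is finite by \eqref{eq:product}. The main inequality and (1) now follow from Theorem \ref{thm:cdim} and Proposition \ref{prop:fixed}, since $\cdim(A)\leq n$.

Subalgebras of type I algebras are of type I, so (2) follows in the same way from Theorem \ref{thm:typeI}. Finally, a C*-algebra has no nonzero elementary subquotients if and only if none of its hereditary subalgebras has a character; see \cite[Theorem 3.1]{TV}. So (3) follows from Proposition \ref{prop:fixed} and part (2) of Theorem \ref{thm:O}.
\end{proof}

\subsection{Sharpness}

We use a theorem of Levin \cite{Le}: every compact metrizable space of rational cohomological dimension one is the orbit space of a free action of a Cantor group on a one-dimensional compact metrizable space.

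\begin{example}
Let $n\geq d\geq1$. Start with a triangle, and repeatedly subdivide and replace every two-simplex with a M\"obius band. The inverse limit is a Pontryagin surface $S$ with $\dim_{\mathbb Q}S=1$ and $\dim_{\mathbb Z/2}S=2$; see \cite{Dr}. Each finite stage is a connected surface with nonempty boundary, and so it is homotopy equivalent to a graph.

Write $S=S'/\Gamma$ as in Levin's theorem. The group $K=\Gamma^d$ acts freely on $X=(S')^d\times[0,1]^{n-d}$, with orbit space $Y=S^d\times[0,1]^{n-d}$, where the exponents denote Cartesian powers. We have $\dim X\leq n$, while $\dim Y\geq\dim_{\mathbb Z/2}Y=n+d$ by the K\"unneth formula.

For an open normal subgroup $H$ of $K$, the finite covering $X/H\to Y$ is pulled back from a finite stage, hence from a complex of dimension $d$. It is therefore trivial over each member of a cover of $Y$ by $d+1$ open sets. A partition of unity gives equivariant order zero maps $C(K/H)\to C(X)$ whose values at $1$ add up to $1$. Letting $H$ shrink, we obtain \eqref{eq:towers}. Part (2) of Theorem \ref{thm:main} now forces
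\[
\dn(C(X))=n,\qquad\dR(C(X),\alpha)=d,\qquad\dn(C(X)^\alpha)=n+d.
\]
\end{example}

Thus, for $n\geq d$, the bound in part (2) of Theorem \ref{thm:main} is exact, and the best general bound lies between $n+d$ and $n+d+2$. For arbitrary $n,d\geq1$, apply Levin's theorem to a $d$-dimensional compactum of rational cohomological dimension one \cite{Dr}, and multiply by $[0,1]^{n-1}$. The same argument gives an action of Rokhlin dimension at most $d$, on an algebra of nuclear dimension $n$, whose fixed point algebra has nuclear dimension $n+d-1$. In particular, part (1) of Theorem \ref{thm:main} does not extend to arbitrary compact groups.

\begin{thebibliography}{99}

\bibitem{BW} L.~Brake and W.~Winter, \emph{The Toeplitz algebra has nuclear dimension one}, Bull. Lond. Math. Soc. \textbf{51} (2019), 554--562.

\bibitem{DY} K.~De Commer and M.~Yamashita, \emph{A construction of finite index C*-algebra inclusions from free actions of compact quantum groups}, arXiv:1201.4022.

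\bibitem{Dr} A.~N. Dranishnikov, \emph{Cohomological dimension theory of compact metric spaces}, arXiv:math/0501523.

\bibitem{En} R.~Engelking, \emph{Theory of dimensions, finite and infinite}, Heldermann, 1995.

\bibitem{EFS} S.~Evington, G.~Faurot, and C.~Schafhauser, \emph{The nuclear dimension of extensions and graph C*-algebras}, arXiv:2611.03082.

\bibitem{ENSW} S.~Evington, A.~C.~S. Ng, A.~Sims, and S.~White, \emph{Nuclear dimension of extensions of commutative C*-algebras by Kirchberg algebras}, arXiv:2409.12872.

\bibitem{Ga1} E.~Gardella, \emph{Rokhlin dimension for compact group actions}, arXiv:1407.1277.

\bibitem{Ga2} E.~Gardella, \emph{Regularity properties and Rokhlin dimension for compact group actions}, arXiv:1407.5485.

\bibitem{GHS} E.~Gardella, I.~Hirshberg, and L.~Santiago, \emph{Rokhlin dimension: duality, tracial properties, and crossed products}, arXiv:1709.00222.

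\bibitem{GKL} E.~Gardella, M.~Kalantar, and M.~Lupini, \emph{Model theory and Rokhlin dimension for compact quantum group actions}, arXiv:1703.10999.

\bibitem{GT} R.~Gardner and A.~Tikuisis, \emph{The nuclear dimension of extensions of commutative C*-algebras by the compact operators}, preprint, 2022.

\bibitem{Gl} A.~M. Gleason, \emph{Spaces with a compact Lie group of transformations}, Proc. Amer. Math. Soc. \textbf{1} (1950), 35--43.

\bibitem{GLZZ} L.~Guo, K.~Li, J.~Zhang, and J.~Zhu, \emph{Nuclear dimension of uniform Roe algebras}, arXiv:2611.18311.

\bibitem{HR} N.~Higson and J.~Roe, \emph{Analytic K-homology}, Oxford University Press, 2000.

\bibitem{HP} I.~Hirshberg and N.~C. Phillips, \emph{Rokhlin dimension: obstructions and permanence properties}, arXiv:1410.6581.

\bibitem{HWZ} I.~Hirshberg, W.~Winter, and J.~Zacharias, \emph{Rokhlin dimension and C*-dynamics}, Comm. Math. Phys. \textbf{335} (2015), 637--670.

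\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam, \emph{Central sequence C*-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. \textbf{695} (2014), 175--214.

\bibitem{KW} E.~Kirchberg and W.~Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. \textbf{15} (2004), 63--85.

\bibitem{Le} M.~Levin, \emph{Resolving rational cohomological dimension via a Cantor group action}, arXiv:1309.7489.

\bibitem{Lin} H.~Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. \textbf{13} (1997), 193--233.

\bibitem{Lo} T.~A. Loring, \emph{Lifting solutions to perturbing problems in C*-algebras}, Fields Institute Monographs, vol.~8, Amer. Math. Soc., 1997.

\bibitem{O1} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{The Kirchberg--R{\o}rdam character criterion}, preprint, September 2026, github.com/openai/math.

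\bibitem{RT} L.~Robert and A.~Tikuisis, \emph{Nuclear dimension and $\Z$-stability of non-simple C*-algebras}, Trans. Amer. Math. Soc. \textbf{369} (2017), 4631--4670.

\bibitem{STW} C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Nuclear C*-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{TV} H.~Thiel and E.~Vilalta, \emph{Nowhere scattered C*-algebras}, J. Noncommut. Geom. \textbf{18} (2024), 231--263.

\bibitem{TW} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing C*-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3999--4029.

\bibitem{Wi} W.~Winter, \emph{Nuclear dimension and $\Z$-stability of pure C*-algebras}, Invent. Math. \textbf{187} (2012), 259--342.

\bibitem{WZ1} W.~Winter and J.~Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009), 311--324.

\bibitem{WZ2} W.~Winter and J.~Zacharias, \emph{The nuclear dimension of C*-algebras}, Adv. Math. \textbf{224} (2010), 461--498.

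\end{thebibliography}

\end{document}
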